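\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cE{\mathcal E}
\newcommand\x{\mathbf x}
\newcommand\y{\mathbf y}
\newcommand\e{\mathrm e}
\newcommand\La{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\st{\mathsf t}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
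\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}
\newcommand{\set}[1]{\left\{ #1\right\}}
\newcommand{\pa}[1]{\left( #1\right)}

\begin{document}

\title[Localization in the dilute random XXZ spin chain]{Many-body localization in the dilute random XXZ spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove many-body localization for the random XXZ chain of length $L$, with fixed parameters, when the number of particles, and with it the energy, grows like a power of $L$. For $N\le L^\alpha$ particles, all but a vanishing fraction of the eigenstates are localized in space and in Fock space, have well separated eigenvalues, and are labeled by local integrals of motion. Typical product states do not spread at any time. If $N\to\infty$, the many-body levels have Poisson statistics. These results hold at every disorder and anisotropy for $\alpha<\frac13$, and at strong disorder or large anisotropy for $\alpha<\frac12$. The key step is an estimate, valid at any density, which shows that two many-body levels can be extremely close only if their magnetization profiles nearly coincide.
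\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model and (informal) main result}

A spin-$\frac12$ is described by the space $\C^2$, with basis vectors called spin-up and spin-down. We regard a down spin as a particle. A chain of spins indexed by a finite set $K\subset\Z$ has state space $\otimes_{i\in K}\C^2$. We write $\cN_i$ for the projection onto the down state at the site $i$, and $\sigma_i^\pm$ for the ladder operators at that site. The random XXZ Hamiltonian on $K$ is
\begin{equation}\label{eq:H}
H^K=-\tfrac1{2\Delta}\sum_{\set{i,i+1}\subset K}\pa{\sigma_i^+\sigma_{i+1}^-+\sigma_i^-\sigma_{i+1}^+}+\sum_{i\in K}(1+\lambda\omega_i)\cN_i-\sum_{\set{i,i+1}\subset K}\cN_i\cN_{i+1}.
\end{equation}
Here $\Delta>0$ is the anisotropy and $\lambda>0$ is the disorder. The Ising phase is $\Delta>1$, and $\Delta=1$ is the Heisenberg chain. \emph{The $\omega_i$ are independent, and their common law $\mu$ has a bounded density, with $\set{0,1}\subset\operatorname{supp}\mu\subset[0,1]$.} The Hamiltonian conserves the number of particles, and $H_N^K$ denotes its restriction to the $N$-particle sector. Throughout, $\La=\set{1,\dots,L}$.

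This chain is the standard model for many-body localization (MBL). The MBL picture \cite{BAA,OH,SPA} predicts localized eigenstates, local integrals of motion, permanent memory of the initial state, and Poisson statistics for the many-body levels; see \cite{Hu} for an introduction. The localization theorems available for \eqref{eq:H} at fixed parameters bound either the number of particles or the energy, independently of $L$. Elgart and Klein \cite{EK25}, who treat any fixed energy interval, stress that evidence for an MBL phase requires energies that grow with the system. They also point to the lack of a level spacing estimate as an obstacle to the construction of local integrals of motion.

We establish the four predictions in a regime where the particle number and the energy grow like a power of the volume.

\begin{theorem}[Informal formulation]\label{thm:informal}
Let $0<\alpha<\frac12$. If $\alpha<\frac13$, let $\Delta,\lambda>0$ be arbitrary. Otherwise, let $\lambda$ be large (given $\Delta$ and $\alpha$), or let $\Delta$ be large (given $\lambda$ and $\alpha$). Then the following holds for $N\le L^\alpha$ as $L\to\infty$.
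\begin{enumerate}
\item With probability tending to one, all but a vanishing fraction of the $\binom LN$ eigenvectors of $H_N^\La$ are close to Slater determinants of localized orbitals, and decay exponentially away from them in Fock space. Their eigenvalues are simple and are separated from the rest of the spectrum by $L^{-CN}$.
\item On the corresponding subspace, the occupation numbers of the orbitals are close in norm to exact, commuting integrals of motion.
\item For all but a vanishing fraction of the initial configurations, every particle stays near its initial position for all times.
\item If $N\to\infty$, the unfolded spectrum of $H^\La_N$, seen from a uniformly chosen point, converges to a Poisson process.
\end{enumerate}
\end{theorem}

The precise statements are Theorems \ref{thm:eig}, \ref{thm:dyn} and \ref{thm:poisson}. The eigenvalues in question are typically of order $N$, and the parameters do not depend on $N$ or $L$. We do not prove MBL at positive density. Also, in contrast with \cite{EK25}, our results concern finite chains, and they leave out a small fraction of the eigenstates.

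It is easy to construct approximate eigenvectors when the particles are far apart. The difficulty is to pass to true eigenvectors and infinite times. The spectrum of $H_N^\La$ has about $(L/N)^N$ points, which are driven by only $L$ random variables. It also contains states in which many particles are close together, and nothing is known about those states. We avoid analyzing them. The derivative of an eigenvalue in $\omega_i$ is $\lambda$ times the particle density at $i$, and the number of crossings of the eigenvalue curves is bounded by the degree of a determinant. As a result, the density profile of an eigenvector is a H\"older continuous function of its \emph{energy}, with constant $L^{CN}$. An approximate eigenvector of precision $L^{-C'N}$ that can be recognized from its profile is then close to a true one.

\subsection{Relation with existing results and open problems}

For a fixed number of particles, localization was proved by Chulaevsky and Suhov \cite{CS} and by Aizenman and Warzel \cite{AW}, in a parameter region that depends on that number. For the XXZ chain, the droplet spectrum was treated by Beaud and Warzel \cite{BW} and by Elgart, Klein and Stolz \cite{EKS}. Elgart and Klein reached arbitrary fixed energy intervals in \cite{EK22}. They then obtained localization \cite{EK25} and a logarithmic light cone \cite{EK26} for the infinite chain. Their parameter region depends on the interval. We use \cite{AW,EK25} as input, but only for a number of particles that depends on $\alpha$ alone.

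At positive density, Imbrie \cite{Im} derived MBL for an Ising chain in random fields from an unproved assumption of limited level attraction. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} use rare nonresonant regions to exclude normal heat conduction at strong disorder. Poisson statistics is due to Minami \cite{Mi} for the lattice Anderson model. De Roeck and Hannani \cite{DH} proved it, together with localization, for the quantum sun model, whose couplings decay exponentially with the distance from a central dot. We know of no earlier proof of Poisson statistics for the many-body levels of the interacting XXZ chain.

Several ideas below have precedents. Yin, Nandkishore and Lucas \cite{YNL} obtain eigenstate localization for code Hamiltonians by comparing an exponentially small leakage with the level spacing. Controlling resonances through the degree of a resultant is familiar from quasi-periodic operators \cite{GS}. Lemma \ref{lem:one} is a variant of a lemma of Klopp \cite[Lemma 2.4]{Kl}. We identify the Poisson limit through Chen's characterization of the Poisson law \cite{Ch}.

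There is a heuristic reason for the exponent $\frac12$. Bringing together a few particles that are $L/N$ apart has amplitude $\e^{-cL/N}$, and this falls below the level spacing $L^{-cN}$ only when $N$ is at most about $\sqrt L$. For larger $N$, dilute states can resonate with dense bubbles, which are expected to be mobile at weak disorder \cite{DHMS}. We therefore expect that going beyond $\frac12$ requires control of dense states. That problem remains open.

\section{Main results and technical steps}\label{sec:results}

Let $\cP_n(K)$ be the collection of $n$-element subsets of $K$. For $\x\in\cP_n(K)$, let $\phi_\x$ be the product state with particles at $\x$, so that $H_n^K$ acts on $\ell^2(\cP_n(K))$. For $X\subset\La$ we set $[X]_s=\set{i\in\La:\dist(i,X)\le s}$. The eigencorrelator is
\[
\cQ^K(\x,\y)=\sum_{E\in\sigma(H_n^K)}\abs{\scal{\phi_\x,\chi_{\set E}(H_n^K)\phi_\y}},\qquad \x,\y\in\cP_n(K).
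\]
Let $d_H$ be the Hausdorff distance. Our input is localization for at most $k$ particles:

\smallskip\noindent
\textbf{Condition $(\mathrm L_k)$.} \emph{There are $C,\gamma>0$ such that $\E\,\cQ^I(\x,\y)\le C\e^{-\gamma d_H(\x,\y)}$ for all finite intervals $I\subset\Z$, all $1\le n\le k$, and all $\x,\y\in\cP_n(I)$.}
\smallskip

We use the Jordan--Wigner identification $\phi_\x=\delta_{x_1}\wedge\dots\wedge\delta_{x_n}$, where $x_1<\dots<x_n$. With $h^K=H_1^K$, it gives
\begin{equation}\label{eq:fermi}
H^K=\mathrm d\Gamma(h^K)-\sum_{\set{i,i+1}\subset K}\cN_i\cN_{i+1},\qquad \cN_i=c_i^*c_i .
\end{equation}
The operator $h^K$ is the Anderson Hamiltonian with hopping $-\frac1{2\Delta}$ and potential $1+\lambda\omega_i$.

\begin{proposition}\label{prop:input}
Condition $(\mathrm L_1)$ holds for all $\Delta,\lambda>0$. Given $k$ and $\lambda$, Condition $(\mathrm L_k)$ holds for all large $\Delta$. Given $k$ and $\Delta$, it holds for all large $\lambda$.
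\end{proposition}

\begin{proof}
The first statement is the Kunz--Souillard bound \cite{KS}.

By \cite[Theorems 2.3 and 2.4]{EK25}, given $\lambda$ and $E_0$, for all large $\Delta$ the bound in $(\mathrm L_k)$ holds for every $n$ if the sum defining $\cQ^I$ is restricted to $E\le E_0$. Take $E_0=k(2+\lambda)$, which bounds $H_n^I$ for $n\le k$ and $\Delta\ge1$. This is the second statement.

Aizenman and Warzel prove the bound in $(\mathrm L_k)$ for at most $k$ distinguishable particles with a given finite range interaction, at large disorder. It is the finite volume estimate from which they deduce \cite[Theorem 1.1]{AW}. By \eqref{eq:fermi}, $H_n^I$ is, up to normalization, the restriction of such an operator to antisymmetric functions. Antisymmetrizing costs a factor $n!$.
\end{proof}

The spectrum of $h^\La$ is simple. Let $u_1,\dots,u_L$ be its real normalized eigenvectors, the \emph{orbitals}, and let $\eps_j$ be the corresponding eigenvalues. The \emph{center} $z_j$ is the leftmost maximum point of $\abs{u_j}$. We choose the labels so that $z_1\le\dots\le z_L$. Let $b_j^*=\sum_iu_j(i)c_i^*$ and $n_j=b_j^*b_j$. For a set of labels $S=\set{j_1<\dots<j_N}$ we set
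\[
\Phi_S=u_{j_1}\wedge\dots\wedge u_{j_N},\qquad \eps_S=\sum_{j\in S}\eps_j,\qquad Z_S=\set{z_j:j\in S}.
\]
Given $k$ and $A$, a sequence $x_1\le\dots\le x_N$ is called \emph{$A$-sparse} if
\begin{equation}\label{eq:sparse}
x_{m+1}-x_m\ge A\log L\qquad\text{and}\qquad x_{m+k}-x_m\ge AN\log L
\end{equation}
whenever the indices make sense. We call $S$ \emph{sparse} if $z_{j_1},\dots,z_{j_N}$ is $A$-sparse.

\begin{theorem}[Eigenstate localization and level spacing]\label{thm:eig}
Assume $(\mathrm L_k)$ and let $p\ge1$. There are $C_1$ and $A_0$ with the following property. Let $A\ge A_0$, let $L$ be large, and set
\[
\eta=L^{-\gamma A/(6k^2)}.
\]
Then there is an event $\cE$, with $\P(\cE)\ge1-L^{-p}$, on which the following holds for every $N\ge1$. To each sparse $S$ with $\abs S=N$ corresponds a unit eigenvector $\Psi_S$ of $H_N^\La$, with eigenvalue $E_S$, such that:
\begin{enumerate}
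\item $\abs{E_S-\eps_S}\le\eta$, and $\abs{\scal{\Phi_T,\Psi_S-\Phi_S}}\le\eta^{\max\set{1,\abs{S\setminus T}}}$ for all $T$ with $\abs T=N$.
\item $\norm{\cN_i\Psi_S}\le L^{C_1}\e^{-\gamma\dist(i,Z_S)}+\eta^N$ for all $i\in\La$.
\item $E_S$ is simple, and its distance to the rest of $\sigma(H_N^\La)$ is at least $L^{-C_1N}$.
\end{enumerate}
Moreover, on $\cE$ the fraction of $N$-element sets $S$ that are not sparse is at most
\begin{equation}\label{eq:fraction}
C_A\pa{\frac{N^2\log L}L+N\pa{\frac{N^2\log L}L}^k}.
\end{equation}
\end{theorem}

By (i), distinct sparse sets give distinct eigenvectors. Let $\Pi$ be the projection onto the span of the $\Phi_S$ with $S$ sparse and $\abs S=N$.

\begin{theorem}[Integrals of motion and dynamical localization]\label{thm:dyn}
In the setting of Theorem \ref{thm:eig}, the following holds for every $N$.
\begin{enumerate}
\item On $\cE$ there is a unitary $U$ such that $U^*H_N^\La U$ is diagonal in the basis $\set{\Phi_S}$ and $\norm{(U-1)\Pi}\le3L^2\eta$. The projections $\tau_j=Un_jU^*$ commute with $H_N^\La$ and with each other, and $\norm{(\tau_j-n_j)\Pi}\le6L^2\eta$.
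\item If $\x\in\cP_N(\La)$ is $2A$-sparse, then for all $i\in\La$
\[
\E\sup_{\abs f\le1}\norm{\cN_if(H_N^\La)\phi_\x}\le C\e^{-\gamma\dist(i,\x)}+L^3\eta+L^{-p}.
\]
Furthermore, let $\cN^{I_m}$ count the particles in $I_m=\set{i:\abs{i-x_m}<A\log L}$. On $\cE$ we have $\norm{(\cN^{I_m}-1)f(H_N^\La)\phi_\x}\le L^4\eta$ for all $m$ and all $\abs f\le1$.
\end{enumerate}
\end{theorem}

Taking $f(E)=\e^{-itE}$ gives bounds that are uniform in time, with no restriction on the energy.

Let $\nu$ be the density of states measure of $h^\Z$, that is, the expectation of its spectral measure at $\delta_0$. It has a bounded density. Let $\bar\eps$ and $\sigma^2$ be its mean and variance, and let $G_N$ be the distribution function of the Gaussian law with mean $N\bar\eps$ and variance $N\sigma^2$.

\begin{theorem}[Poisson statistics]\label{thm:poisson}
Assume $(\mathrm L_k)$. Let $N=N_L\to\infty$ with $N\le L^\alpha$, where $\alpha<\frac k{2k+1}$. Let $E_1,\dots,E_D$, with $D=\binom LN$, be the eigenvalues of $H_N^\La$, and let $\st$ be uniform on $[0,D]$ and independent of $\omega$. Then the point process $\sum_a\delta_{DG_N(E_a)-\st}$ converges in distribution, as $L\to\infty$, to the Poisson process on $\R$ with intensity one.
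\end{theorem}

If $N\le L^\alpha$ with $\alpha<\frac k{2k+1}$, then \eqref{eq:fraction} tends to zero. The count that proves \eqref{eq:fraction} also shows that almost all configurations are $2A$-sparse. Since $\frac k{2k+1}$ equals $\frac13$ for $k=1$ and increases to $\frac12$, Theorem \ref{thm:informal} follows from these theorems and Proposition \ref{prop:input}.

We now state the main technical result. It requires neither localization nor low density. The \emph{profile} of a unit vector $\psi$ is the function $\rho_\psi(i)=\norm{\cN_i\psi}^2$ on $\La$.

\begin{theorem}[Level crossing estimate]\label{thm:cross}
Let $K,K'\subset\La$ and $n\ge1$. Almost surely, all unit vectors in an eigenspace of $H_n^K$ have the same profile. Let $(\psi_a,E_a)_{a\le d}$ and $(\psi'_b,E'_b)_{b\le d'}$ be orthonormal eigenbases of $H_n^K$ and $H_n^{K'}$, with their eigenvalues. Then for all $i\in\La$ and all Borel $F\colon\R\to[0,\infty]$,
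\begin{equation}\label{eq:cross}
\E\sum_{a,b}\abs{\rho_{\psi_a}(i)-\rho_{\psi'_b}(i)}F(E_a-E'_b)\le\frac{\norm\mu_\infty}\lambda\,dd'\int_\R F(s)\,\mathrm ds,
\end{equation}
where $\norm\mu_\infty$ is the supremum of the density of $\mu$, and $0\cdot\infty=0$.
\end{theorem}

\begin{remark}
Take $K=K'=\La$ and any $n$, for instance $n=\lfloor L/2\rfloor$. The probability that two eigenvalues lie within $\delta$ of each other while their profiles differ somewhere by $g$ is at most $CL4^L\delta/g$. This is a bound of the form assumed in \cite{Im}, for those pairs of levels that the magnetization can tell apart.
\end{remark}

Section \ref{sec:basic} collects basic properties of the chain. Theorems \ref{thm:cross}, \ref{thm:eig}, \ref{thm:dyn} and \ref{thm:poisson} are proved in Sections \ref{sec:cross}, \ref{sec:eig}, \ref{sec:dyn} and \ref{sec:poisson}, respectively. The appendices contain a lemma on one-particle profiles and a local limit theorem.

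Constants $C$ may change from line to line and may depend on $\Delta,\lambda,\mu,k$ and $p$. They never depend on $L$ or $N$, and before Section \ref{sec:poisson} they do not depend on $A$. We always take $A$ large, and then $L$ large.

\section{Basic features of the XXZ spin chain}\label{sec:basic}

We have $\norm{H_n^K}\le\kappa n$, where $\kappa=1+\Delta^{-1}+\lambda$. If $K\subset K'$, we regard $\ell^2(\cP_n(K))$ as a subspace of $\ell^2(\cP_n(K'))$, and let $P_K$ be the projection onto it. Then
\begin{equation}\label{eq:compress}
H_n^K=P_KH_n^{K'}P_K\quad\text{on }\Ran P_K,\qquad 1-P_K\le\sum_{i\in K'\setminus K}\cN_i .
\end{equation}
Let $\partial K$ be the set of sites in $K$ that have a neighbor in $\La\setminus K$. The operator $(1-P_K)H^{K'}P_K$ consists of the hops out of $K$. Hence, if $K\subset K'\subset\La$ and $H^K_n\xi=E\xi$,
\begin{equation}\label{eq:leak}
\norm{(H_n^{K'}-E)\xi}\le\Delta^{-1}\sum_{i\in\partial K}\norm{\cN_i\xi}.
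\end{equation}
If $K$ has connected components $K_1,\dots,K_q$, listed from left to right, then $H^K=\sum_mH^{K_m}$. The products $\xi_1\wedge\dots\wedge\xi_q$ of eigenvectors of the $H^{K_m}$ with definite particle numbers form an eigenbasis of $H^K$.

We repeatedly use the following consequence of the spectral theorem. If $\xi$ is a unit vector and $\norm{(H-E)\xi}\le\eps$, then $H$ has an eigenvalue $E'$ with $\abs{E-E'}\le\eps$. If $E'$ is simple and at distance at least $G$ from the rest of the spectrum, then it has a unit eigenvector $\psi$ with
\begin{equation}\label{eq:quasi}
\norm{\psi-\xi}\le4\eps/G .
\end{equation}

Assume $(\mathrm L_k)$, fix $p$, and consider the following events.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $\cQ^I(\x,\y)\le L^{p+2k+4}\e^{-\gamma d_H(\x,\y)}$ for all intervals $I\subset\La$, all $n\le k$, and all $\x,\y\in\cP_n(I)$.
\item\label{E2} For every interval $I\subset\La$, the eigenvalues of $h^I$ are at least $L^{-p-6}$ apart.
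\item\label{E3} $\dist(\sigma(h^J),\sigma(h^{J'}))\ge L^{-p-4}$ for all disjoint intervals $J,J'\subset\La$ with at most three sites each.
\end{enumerate}
Each fails with probability at most $CL^{-p-2}$. For \ref{E1}, use Markov's inequality and a union bound. For \ref{E2}, Minami's estimate \cite{Mi} shows that $h^I$ has a gap smaller than $\delta$ with probability at most $C\abs I^2\delta$. For \ref{E3}, condition on the variables in $J'$ and use Wegner's estimate for $h^J$.

Since $\abs{u_j(z_j)}\ge L^{-1/2}$, the event \ref{E1} implies
\begin{equation}\label{eq:orbital}
\abs{u_j(i)}\le L^C\e^{-\gamma\abs{i-z_j}}\qquad\text{for all }i,j.
\end{equation}
In particular, an orbital centered in an interval $J$ has at least half of its mass in $[J]_{C\log L}$. Summing over the orbitals, we get
\begin{equation}\label{eq:centers}
\#\set{j:z_j\in J}\le2\abs J+C\log L .
\end{equation}

The next lemma, proved in Appendix \ref{app:one}, says that one-particle eigenvectors can be recognized from their profiles.

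\begin{lemma}\label{lem:one}
Let $a_0=2p+14$ and let $L$ be large. On \ref{E2} and \ref{E3}, if $I\subset\La$ is an interval with $\abs I\ge12$, and $u,v$ are real orthonormal eigenvectors of $h^I$, then $\norm{u^2-v^2}_\infty\ge L^{-a_0}$.
\end{lemma}

\section{Proof of Theorem \ref{thm:cross}}\label{sec:cross}

Fix all variables except $t=\omega_i$. Then $H_n^K$ is affine in $t$, with slope $\lambda\cN_i$ (which vanishes if $i\notin K$). By Rellich's theorem \cite[Section II.6]{Ka}, its eigenvalues can be labeled as real analytic functions $E_a(t)$, with analytic eigenprojections. Except at finitely many $t\in[0,1]$, two branches agree at $t$ only if they agree identically. At a nonexceptional $t$, let $P$ be the projection onto the eigenspace of $E_a(t)$. Differentiating $(H_n^K-E_a)P=0$ and multiplying by $P$ on the left gives
\[
\lambda P\cN_iP=\frac{\mathrm dE_a}{\mathrm dt}P .
\]
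So $\lambda\rho_\psi(i)=\mathrm dE_a/\mathrm dt$ for every unit vector $\psi\in\Ran P$. By Fubini's theorem, this proves the first statement.

Label the eigenvalues of $H_n^{K'}$ in the same way, and set $f_{ab}(t)=E_a(t)-E'_b(t)$. For $s\in\R$,
\[
\prod_{a,b}\pa{f_{ab}(t)-s}=\det\pa{H_n^K\otimes1-1\otimes H_n^{K'}-s}
\]
is a polynomial in $t$ of degree at most $dd'$. It vanishes identically only if some $f_{ab}$ is constantly equal to $s$, which happens for finitely many $s$. For all other $s$, counting zeros with multiplicity gives $\sum_{a,b}\#\set{t:f_{ab}(t)=s}\le dd'$. The change of variables formula yields
\[
\sum_{a,b}\int_0^1\abs{\frac{\mathrm df_{ab}}{\mathrm dt}}F(f_{ab}(t))\,\mathrm dt=\int_\R F(s)\sum_{a,b}\#\set{t\in[0,1]:f_{ab}(t)=s}\,\mathrm ds\le dd'\int_\R F .
\]
Since $\mathrm df_{ab}/\mathrm dt=\lambda(\rho_{\psi_a}(i)-\rho_{\psi'_b}(i))$ for almost every $t$, the estimate \eqref{eq:cross} follows. \qed

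\section{Proof of Theorem \ref{thm:eig}}\label{sec:eig}

Call $K\subset\La$ \emph{$n$-admissible} if it is a union of at most $n$ intervals. There are at most $L^{2n}$ such sets. Let $\theta=p+9$ and consider the following event.
\begin{enumerate}[label=(E\arabic*),start=4]
\item\label{E4} For all $n\ge1$, all $n$-admissible $K,K'$, and all unit eigenvectors $\psi$ of $H_n^K$ and $\psi'$ of $H_n^{K'}$, with eigenvalues $E$ and $E'$,
\[
\norm{\rho_\psi-\rho_{\psi'}}_\infty\le L^{\theta n}\abs{E-E'}^{1/2}.
\]
\end{enumerate}
Apply Theorem \ref{thm:cross} with $F(s)=\abs s^{-1/2}\chi_{[-2\kappa n,2\kappa n]}(s)$ and $d,d'\le L^n$. By Markov's inequality and a union bound over $n,K,K'$ and $i$, the event \ref{E4} fails with probability at most $\sum_nC\sqrt n\,L^{6n+1-\theta n}\le CL^{-p-2}$.

Let $\cE$ be the intersection of \ref{E1}--\ref{E4}. Then $\P(\cE)\ge1-L^{-p}$. The rest of this section is deterministic and takes place on $\cE$.

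A unit eigenvector $\xi$ of $H_n^K$ is \emph{$g$-distinguished}, for $0<g\le1$, if $\norm{\rho_\xi-\rho_{\xi'}}_\infty\ge g$ for every unit eigenvector $\xi'$ of $H_n^K$ orthogonal to $\xi$. If $K$ is $n$-admissible, \ref{E4} then shows that the eigenvalue $E$ of $\xi$ is simple, and that
\begin{equation}\label{eq:gap}
\dist\pa{E,\sigma(H_n^K)\setminus\set E}\ge\pa{gL^{-\theta n}}^2 .
\end{equation}
The next two lemmas show that this property survives taking products and enlarging the volume.

\begin{lemma}\label{lem:product}
Let $K\subset\La$ have connected components $K_1,\dots,K_q$, and let $g\le1/L$. If $\xi_m$ is a $g$-distinguished eigenvector of $H^{K_m}_{n_m}$, with $n_m\ge1$, for each $m$, then $\xi=\xi_1\wedge\dots\wedge\xi_q$ is a $g$-distinguished eigenvector of $H_n^K$, where $n=\sum_mn_m$.
\end{lemma}

\begin{proof}
Choose an orthonormal eigenbasis of product vectors that contains $\xi$. A unit eigenvector orthogonal to $\xi$ shares its eigenspace with a basis vector $\xi'\ne\xi$. By \ref{E4}, it also shares its profile. For some $m$, the $m$-th factor of $\xi'$ differs from $\xi_m$. If it has $n_m$ particles, it is orthogonal to $\xi_m$, and the profiles differ by at least $g$ somewhere in $K_m$. Otherwise, their sums over $K_m$ differ by at least one, so they differ by at least $1/L$ at some site.
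\end{proof}

\begin{lemma}\label{lem:extend}
Let $a>0$ and $b=8a+10\theta+8$. Let $K\subset K'$ be $n$-admissible, and let $\xi$ be an $L^{-an}$-distinguished eigenvector of $H_n^K$ with eigenvalue $E$. Suppose that
\[
\eps:=\norm{(H_n^{K'}-E)\xi}\le L^{-bn}.
\]
Then $H_n^{K'}$ has an $L^{-bn}$-distinguished eigenvector $\psi$, with eigenvalue $E'$, such that $\abs{E'-E}\le\eps$ and $\norm{\psi-\xi}\le L^{bn}\eps$.
\end{lemma}

\begin{proof}
Set $g=L^{-an}$, $M=L^{\theta n}$, $G=(g/M)^2$, and $t=G^2/(64\kappa^2n^2L)$. We first claim that every unit eigenvector $\varphi$ of $H_n^{K'}$ satisfies
\begin{equation}\label{eq:claim}
\norm{\rho_\varphi-\rho_\xi}_\infty\le t\quad\Longrightarrow\quad\abs{\scal{\varphi,\xi}}^2>\tfrac12 .
\end{equation}
Let $e$ be the eigenvalue of $\varphi$. Since $\rho_\xi$ vanishes outside $K$, \eqref{eq:compress} gives $\norm{(1-P_K)\varphi}^2\le Lt\le\frac14$, and
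\[
\norm{(H_n^K-e)P_K\varphi}=\norm{P_KH_n^{K'}(1-P_K)\varphi}\le\kappa n\sqrt{Lt}=\tfrac18G .
\]
Thus $H_n^K$ has an eigenvalue $e'$ with $\abs{e'-e}\le G/4$. By \ref{E4}, the profile of a corresponding eigenvector is within $M\sqrt{G/4}=g/2$ of $\rho_\varphi$, hence within $g/2+t<g$ of $\rho_\xi$. As $\xi$ is $g$-distinguished, $e'=E$. Therefore $\norm{(H_n^K-E)P_K\varphi}\le\frac38G$. By \eqref{eq:gap}, the component of $P_K\varphi$ orthogonal to $\xi$ has norm at most $\frac38$. So $\abs{\scal{\varphi,\xi}}^2\ge1-\frac14-\frac9{64}>\frac12$, which proves \eqref{eq:claim}.

For large $L$ we have $t\ge L^{-(4a+4\theta+3)n}$, and hence $G':=(t/2M)^2\ge4L^{-bn}$. Let $\psi$ be a unit eigenvector of $H_n^{K'}$ with eigenvalue $E'$, where $\abs{E'-E}\le\eps$. By \ref{E4}, $\norm{\rho_\psi-\rho_\xi}_\infty\le M\sqrt\eps\le t/2$. Two orthogonal unit vectors cannot both satisfy the conclusion of \eqref{eq:claim}. Hence every unit eigenvector $\varphi$ orthogonal to $\psi$ has $\norm{\rho_\varphi-\rho_\xi}_\infty>t$, and so $\psi$ is $t/2$-distinguished. By \eqref{eq:gap}, $E'$ is at distance at least $G'$ from the other eigenvalues. After a choice of phase, \eqref{eq:quasi} gives $\norm{\psi-\xi}\le4\eps/G'\le L^{bn}\eps$.
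\end{proof}

We now construct $\Psi_S$ in three steps. Let $S$ be sparse with $\abs S=N$, and set
\begin{equation}\label{eq:scales}
r=\left\lfloor\frac{A\log L}{3k}\right\rfloor,\qquad\ell=Nr,\qquad\eta_0=L^{-\gamma A/(4k)} .
\end{equation}
For each constant $C$ that appears below, $L^C\e^{-\gamma r}\le\eta_0$ once $A$ is large.

\smallskip\noindent\emph{Step 1: single particles.}
The intervals $B_j=[\set{z_j}]_r$, $j\in S$, are disjoint and not adjacent. By \eqref{eq:orbital}, the restriction of $u_j$ to $B_j$ is an approximate eigenvector of $h^{B_j}$, with error $L^C\e^{-\gamma r}$. By \ref{E2} and \eqref{eq:quasi}, $h^{B_j}$ has a unit eigenvector $v_j$ with $\norm{v_j-u_j}\le L^C\e^{-\gamma r}$, whose eigenvalue is within $L^C\e^{-\gamma r}$ of $\eps_j$. By Lemma \ref{lem:one}, $v_j$ is $L^{-a_0}$-distinguished.

\smallskip\noindent\emph{Step 2: clusters.}
Let $K_1,\dots,K_q$ be the connected components of $K_S=[Z_S]_\ell$, and let $S_m=\set{j\in S:z_j\in K_m}$. Consecutive centers in one component are at most $2\ell+1$ apart, and $k(2\ell+1)<AN\log L$. So \eqref{eq:sparse} gives $1\le\abs{S_m}\le k$.

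By Lemma \ref{lem:product}, $\bigwedge_{j\in S_m}v_j$ is an $L^{-a_0}$-distinguished eigenvector of the Hamiltonian on $\bigcup_{j\in S_m}B_j$. By \eqref{eq:leak} and \eqref{eq:orbital}, it is an approximate eigenvector of $H^{K_m}$, with error $L^C\e^{-\gamma r}$. We apply Lemma \ref{lem:extend} with $n=\abs{S_m}\le k$. It gives an $L^{-a_1}$-distinguished eigenvector $\xi_m$ of $H^{K_m}_{\abs{S_m}}$, where $a_1\ge1$ does not depend on $A$. Its eigenvalue $e_m$ is simple, and
\begin{equation}\label{eq:cluster}
\norm{\xi_m-\Phi_{S_m}}\le\eta_0,\qquad\abs{e_m-\eps_{S_m}}\le\eta_0 .
\end{equation}

The precision $\eta_0$ is far too poor for the last step. We need decay of $\xi_m$ on the scale $\ell$, and this is where we use $(\mathrm L_k)$ for more than one particle. Choose a configuration $\x$ with $\abs{\Phi_{S_m}(\x)}\ge L^{-k/2}$. Expanding the determinant and using \eqref{eq:orbital}, we see that every point of $\x$ is within $C\log L$ of $Z_{S_m}$. By \eqref{eq:cluster}, $\abs{\xi_m(\x)}\ge\frac12L^{-k/2}$. Since $e_m$ is simple, $\abs{\xi_m(\x)\xi_m(\y)}\le\cQ^{K_m}(\x,\y)$ for all $\y$. If $i\in\y$, then $d_H(\x,\y)\ge\dist(i,Z_S)-C\log L$. Therefore \ref{E1} gives
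\begin{equation}\label{eq:clusterdecay}
\norm{\cN_i\xi_m}\le L^C\e^{-\gamma\dist(i,Z_S)}\qquad\text{for all }i\in K_m .
\end{equation}

\smallskip\noindent\emph{Step 3: the whole chain.}
By Lemma \ref{lem:product}, $\xi_S=\xi_1\wedge\dots\wedge\xi_q$ is an $L^{-a_1}$-distinguished eigenvector of $H_N^{K_S}$. Let $K$ be any $N$-admissible set containing $K_S$. The sites of $\partial K_S$ are at distance $\ell$ from $Z_S$. By \eqref{eq:leak} and \eqref{eq:clusterdecay}, $\xi_S$ is an approximate eigenvector of $H_N^K$, with error $L^C\e^{-\gamma rN}$. We apply Lemma \ref{lem:extend} with $n=N$ and $a=a_1$; the resulting exponent $b$ does not depend on $A$ or $N$. For large $A$ we obtain an $L^{-bN}$-distinguished eigenvector $\Psi_S^K$ of $H_N^K$, with simple eigenvalue $E_S^K$, such that
\begin{equation}\label{eq:global}
\norm{\Psi_S^K-\xi_S}\le\eta_0^N,\qquad\Big|E_S^K-\sum_me_m\Big|\le\eta_0^N .
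\end{equation}
We set $\Psi_S=\Psi_S^\La$ and $E_S=E_S^\La$. (Other sets $K$ will be used in Section \ref{sec:poisson}.)

Part (iii) of the theorem follows from \eqref{eq:gap}. Part (ii) follows from \eqref{eq:clusterdecay} and \eqref{eq:global}. Also, $\abs{E_S-\eps_S}\le(N+1)\eta_0\le\eta$.

To finish (i), write $\xi_m=\Phi_{S_m}+w_m$. By \eqref{eq:cluster}, the coefficients of $w_m$ in the Slater basis have $\ell^1$-norm at most $L^k\eta_0$. This norm is submultiplicative under wedge products. Expand the product $\xi_S$. There are at most $L^s$ terms with $s$ factors of type $w_m$, and such a term contributes to $\Phi_T$ only if $\abs{S\setminus T}\le ks$. Let $n=\max\set{1,\abs{S\setminus T}}\le N$. Then
\[
\abs{\scal{\Phi_T,\Psi_S-\Phi_S}}\le\eta_0^N+\sum_{s\ge n/k}\pa{L^{k+1}\eta_0}^s\le3L^{-\gamma An/(5k^2)}\le\eta^n .
\]

It remains to prove \eqref{eq:fraction}. By \eqref{eq:centers}, at most $CAL\log L$ pairs of labels have centers within $A\log L$ of each other. Likewise, at most $L(CAN\log L)^k$ sets of $k+1$ labels have centers within $AN\log L$ of each other. A uniformly chosen $S$ contains $s$ given labels with probability at most $(N/L)^s$. A union bound gives \eqref{eq:fraction}. \qed

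\section{Proof of Theorem \ref{thm:dyn}}\label{sec:dyn}

We work on $\cE$. The vectors $\Psi_S$, for $S$ sparse, are orthonormal. Assign the remaining vectors of an eigenbasis of $H_N^\La$ to the remaining sets $S$, and define $U\Phi_S=\Psi_S$. For a given $S$ there are at most $L^{2n}$ sets $T$ of the same size with $\abs{S\setminus T}=n$, and the same is true with $S$ and $T$ exchanged. By Theorem \ref{thm:eig}(i), the absolute row and column sums of the matrix of $(U-1)\Pi$ are at most $\eta+\sum_{n\ge1}(L^2\eta)^n$. Schur's test gives
\begin{equation}\label{eq:U}
\norm{(U-1)\Pi}\le3L^2\eta .
\end{equation}
Now $\norm{(U^*-1)\Pi}=\norm{(U-1)\Pi}$, and $n_j$ commutes with $\Pi$. Part (i) follows from
\[
(\tau_j-n_j)\Pi=Un_j(U^*-1)\Pi+(U-1)\Pi n_j .
\]

Let $\x$ be $2A$-sparse. Let $R_m$ be the projection onto the span of the orbitals with $\abs{z_j-x_m}\le\frac A2\log L$, and set $w=R_1\delta_{x_1}\wedge\dots\wedge R_N\delta_{x_N}$. Then $\Pi w=w$, and \eqref{eq:orbital} gives $\norm{\phi_\x-w}\le L^{C-\gamma A/2}\le\eta$.

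Given $\abs f\le1$, let $F=U^*f(H_N^\La)U$. This is a contraction, diagonal in the Slater basis. We have
\[
f(H_N^\La)w-Fw=f(H_N^\La)(1-U)w+(U-1)Fw .
\]
Hence \eqref{eq:U} gives
\begin{equation}\label{eq:Fw}
\norm{f(H_N^\La)\phi_\x-Fw}\le7L^2\eta,\qquad\norm{f(H_N^\La)\phi_\x-F\phi_\x}\le8L^2\eta .
\end{equation}
Since $c_i=\sum_ju_j(i)b_j$ and $F$ commutes with each $n_j$,
\[
\norm{\cN_iF\phi_\x}\le\sum_j\abs{u_j(i)}\norm{n_j\phi_\x}=\sum_j\abs{u_j(i)}\Big(\sum_{x\in\x}u_j(x)^2\Big)^{1/2}\le\sum_{x\in\x}\cQ^\La(\set i,\set x).
\]
The right side does not depend on $f$, and its expectation is at most $C\e^{-\gamma\dist(i,\x)}$. Together with \eqref{eq:Fw} and $\P(\cE^c)\le L^{-p}$, this proves the first bound in (ii).

Finally, let $R=\sum_mR_m$. The vector $Fw$ is a combination of Slater determinants with exactly one orbital in each $\Ran R_m$. Thus
\[
(\cN^{I_m}-1)Fw=\mathrm d\Gamma\big((\chi_{I_m}-R_m)R\big)Fw .
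\]
By \eqref{eq:orbital}, $\norm{(\chi_{I_m}-R_m)R}\le L^{C-\gamma A/2}\le\eta$, so this vector has norm at most $N\eta$. The second bound in (ii) now follows from \eqref{eq:Fw}. \qed

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:poisson}

We show that the spectrum seen from one of its own points looks like the spectrum seen from an independent point. To do so we resample the field near one particle. This moves the chosen level, but not its neighbors.

We use Theorem \ref{thm:eig} with $p=1$ and a fixed large $A$. The abbreviation ``w.h.p.'' means with probability tending to one as $L\to\infty$. Set
\[
w=\lceil AN\log L\rceil,\qquad\zeta=\eta^{N/4}.
\]
We have $Nw/L\le L^{-c}$ for some $c>0$. Since $A$ is large and $N\to\infty$, for each fixed $C$ and large $L$,
\begin{equation}\label{eq:zeta}
L^C\pa{\e^{-\gamma w/2}+\eta^{N-1}}\le\zeta\le L^{-(C_1+2)N}.
\end{equation}
In particular $D\zeta\to0$, and $\zeta$ is much smaller than the gap in Theorem \ref{thm:eig}(iii).

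Label all the eigenvalues of $H_N^\La$ as $E_T$, with $\abs T=N$, extending the labeling of Theorem \ref{thm:eig}. Let $e_T=DG_N(E_T)$, and regard $X_\omega=\sum_T\delta_{e_T}$ as a point process on the circle $\R/D\Z$. Passing to the circle changes the process in a bounded window around $\st$ with probability $O(1/D)$.

\subsection{Resampling}

Choose $y\in\La$ uniformly. Given $\omega$ and $y$, choose a label $j$ with probability $u_j(y)^2$. Then choose $S'$ uniformly among the $(N-1)$-element sets of labels that do not contain $j$, and let $S=S'\cup\set j$. Given $\omega$, the set $S$ is uniform, and given $(\omega,S)$, the label $j$ is uniform in $S$.

Let $B=[\set y]_w$, and let $\omega'$ be obtained from $\omega$ by resampling the variables in $B$. A set of labels $T$ is \emph{remote} if it is sparse and $\dist(y,Z_T)\ge2w$. By \eqref{eq:fraction}, \eqref{eq:centers} and $Nw/L\to0$, all but a fraction $o(1)$ of the sets of size $N$ or $N-1$ are remote on $\cE$. Also, w.h.p.\ $\cE$ holds for both $\omega$ and $\omega'$, the set $S$ is sparse, $S'$ is remote, $\abs{z_j-y}\le w/2$, and $B\subset\set{2,\dots,L-1}$.

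\begin{lemma}\label{lem:couple}
On an extension of the probability space there is a random variable $E^*$ such that $\abs{E_S-E^*}\le3\zeta$ w.h.p., and such that $\st^*=DG_N(E^*)$ has the following property: the total variation distance between the laws of $(\omega',y,\st^*)$ and $(\omega',y,\st)$ tends to zero, where $\st$ is uniform and independent of $(\omega',y)$.
\end{lemma}

\begin{proof}
We will take $E^*=E^{(1)}+E^{(2)}$, where $E^{(1)}$ approximates $\eps_j$ and $E^{(2)}$ approximates $E_{S'}$.

Let $\tilde h$ be the Anderson Hamiltonian on $\Z$ that uses $\omega$ in $B$ and new independent variables elsewhere. Let $E^{(1)}$ be sampled from the spectral measure of $\tilde h$ at $\delta_y$. If $\abs{z_l-y}\le w/2$, then $\norm{(\tilde h-\eps_l)u_l}\le L^{-2}\zeta$ by \eqref{eq:orbital} and \eqref{eq:zeta}. So the spectral projection $P_l$ of $\tilde h$ on $[\eps_l-\zeta,\eps_l+\zeta]$ satisfies $\norm{(1-P_l)u_l}\le L^{-2}$, and
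\[
\norm{P_l\delta_y}^2\ge\abs{\scal{P_lu_l,\delta_y}}^2\ge u_l(y)^2-2L^{-2}.
\]
These energy intervals are disjoint by \ref{E2}. Hence we can couple $E^{(1)}$ with $j$ so that $\abs{E^{(1)}-\eps_j}\le\zeta$ w.h.p.

Let $E^{(2)}$ be a uniformly chosen eigenvalue of $H_{N-1}^{\La\setminus B}$. If $T$ is remote and $\abs T=N-1$, then Theorem \ref{thm:eig}(ii), \eqref{eq:compress} and \eqref{eq:zeta} show that this operator has an eigenvalue within $\zeta$ of $E_T$. By Theorem \ref{thm:eig}(iii), distinct $T$ give distinct eigenvalues. The operator has at most $\binom{L-1}{N-1}$ eigenvalues, which is the number of choices for $S'$. So, conditionally on $\omega,\tilde h,y,j$ and $E^{(1)}$, we can couple $E^{(2)}$ with $S'$ so that $\abs{E^{(2)}-E_{S'}}\le\zeta$ w.h.p.

By \eqref{eq:fermi}, and since $[\sum_l\cN_l\cN_{l+1},c_i^*]=c_i^*(\cN_{i-1}+\cN_{i+1})$, we have w.h.p.
\[
\norm{(H_N^\La-\eps_j-E_{S'})b_j^*\Psi_{S'}}\le\sum_i\abs{u_j(i)}\pa{\norm{\cN_{i-1}\Psi_{S'}}+\norm{\cN_{i+1}\Psi_{S'}}}\le\tfrac12\zeta .
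\]
Here the second factor is small for $i\in B$, and the first is small for $i\notin B$. By \eqref{eq:U}, both $b_j^*\Psi_{S'}$ and $\Psi_S$ are close to $\pm\Phi_S$, so their inner product has modulus at least $\frac12$. Thus $\abs{E_S-\eps_j-E_{S'}}\le\zeta$, and $\abs{E_S-E^*}\le3\zeta$ w.h.p.

Now condition on $(\omega',y)$. The variable $E^{(1)}$ is generated from $\omega_B$ and the new variables, so it has law $\nu$. It is independent of $E^{(2)}$, whose conditional law $\nu^{(2)}$ depends only on $y$ and $\omega_{\La\setminus B}$. W.h.p.\ we have $\abs{E^{(2)}-\eps_{S'}}\le\zeta+\eta$. Since $N^2/L\to0$, the law of $S'$ given $(\omega,y)$ is within $o(1)$ of that of $N-1$ independent uniform labels. Let $\nu_L=L^{-1}\sum_l\delta_{\eps_l}$. As $\nu$ has a density and translations are continuous in $L^1$, we conclude that
\[
\E\norm{\nu^{(2)}*\nu-\nu_L^{*(N-1)}*\nu}_{\mathrm{TV}}\to0 .
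\]
Almost surely, $\nu_L\to\nu$ weakly, and the mean $1+\lambda L^{-1}\sum_i\omega_i$ of $\nu_L$ is $\bar\eps+O(L^{-1/2}\log L)$. By Lemma \ref{lem:llt}, the conditional law of $E^*$ is therefore asymptotic in total variation to the Gaussian law with distribution function $G_N$. The map $DG_N$ sends that law to the uniform one.
\end{proof}

\subsection{Neighboring levels have little overlap}

Let $O(S,T)$ be the number of $l\in S$ with $\dist(z_l,Z_T)\le3w$.

\begin{lemma}\label{lem:overlap}
Fix $R>0$ and $0<\beta<1$. W.h.p.\ there is no sparse $T\ne S$ with $\abs{e_T-e_S}\le R$ and $O(S,T)\ge\beta N$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:couple}, $\abs{E_S-N\bar\eps}\le\sigma\sqrt{N\log L}$ w.h.p. Within distance $\sigma\sqrt N$ of this range we have $G_N'\ge1/L$. So w.h.p.\ $\abs{e_T-e_S}\le R$ implies $\abs{E_T-E_S}\le L^2/D$. Let $\mathcal B$ be the set of pairs $(S,T)$ of distinct sparse sets with $\abs{E_T-E_S}\le L^2/D$ and $O(S,T)\ge\beta N$. Since $S$ is uniform, it suffices to show that $\E(\chi_\cE\abs{\mathcal B})=o(D)$.

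We first check that distinct sparse sets of the same size satisfy
\begin{equation}\label{eq:distinct}
\norm{\rho_{\Phi_S}-\rho_{\Phi_T}}_\infty\ge\tfrac12L^{-a_0}.
\end{equation}
Recall that $\rho_{\Phi_S}=\sum_{l\in S}u_l^2$. Pick $l\in S\setminus T$, and let $r$ be as in \eqref{eq:scales}. If $\dist(z_l,Z_T)>r$, then \eqref{eq:distinct} follows from \eqref{eq:orbital} by evaluating at $z_l$. Otherwise $\abs{z_l-z_{l'}}\le r$ for some $l'\in T$. By Lemma \ref{lem:one}, there is a site $i$ with $\abs{u_l(i)^2-u_{l'}(i)^2}\ge L^{-a_0}$. By \eqref{eq:orbital}, $i$ is within $2r$ of both $z_l$ and $z_{l'}$. The other centers of $S$ and $T$ are then at distance at least $r$ from $i$, and their contribution is negligible. This proves \eqref{eq:distinct}.

Divide $\La$ into $M=\lceil L/w\rceil$ consecutive cells of length $w$, the last one possibly shorter. The \emph{pattern} of $S$ is the nondecreasing sequence $\mathbf c\in\set{1,\dots,M}^N$ of the cells that contain its centers. Let $K(\mathbf c)$ be the union of these cells and their neighbors. This set is $N$-admissible and contains $K_S$. Moreover, $H_N^{K(\mathbf c)}$ has dimension at most $\binom{3Nw}N\le(3\e w)^N$.

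Let $(S,T)\in\mathcal B$ have patterns $(\mathbf c,\mathbf c')$. By \eqref{eq:global}, \eqref{eq:U} and \eqref{eq:distinct}, the eigenvectors $\Psi_S^{K(\mathbf c)}$ and $\Psi_T^{K(\mathbf c')}$ have eigenvalues within $2L^2/D$ of each other, and their profiles differ by at least $\frac14L^{-a_0}$ at some site. Their eigenvalues are simple, and distinct pairs $(S,T)$ give distinct pairs of eigenvectors. We apply Theorem \ref{thm:cross} with $F=\chi_{[-2L^2/D,2L^2/D]}$ and sum over $i$. The expected number, on $\cE$, of pairs in $\mathcal B$ with given patterns is then at most $L^C(3\e w)^{2N}/D$.

It remains to count the patterns. Since $N\le M$, the number of nondecreasing sequences of length $n\le N$ is $\binom{M+n-1}n\le C^N(M/N)^n$. Let $q=\lceil\beta N\rceil$. At least $q$ entries of $\mathbf c$ lie among the at most $7N$ cells within distance three of an entry of $\mathbf c'$. Given $\mathbf c'$, there are at most $2^{8N}$ ways to choose $q$ such entries. So at most $C^N(M/N)^{2N-q}$ pairs of patterns can occur. Using $L\le Mw\le2L$ and $D\ge(L/N)^N$, we obtain
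\[
\E(\chi_\cE\abs{\mathcal B})\le\frac{L^CC^N}D\pa{\frac LN}^{2N}\pa{\frac{Nw}L}^{\beta N}\le D\,L^C\pa{CL^{-c\beta}}^N=o(D),
\]
because $N\to\infty$.
\end{proof}

\subsection{The spectrum seen from one of its points}

Write $X=X_\omega$ and $X'=X_{\omega'}$. If $T$ is remote for $\omega$, then by Theorem \ref{thm:eig}(ii) and \eqref{eq:zeta}
\[
\norm{(H_N^\La(\omega')-E_T)\Psi_T}\le\lambda\sum_{i\in B}\norm{\cN_i\Psi_T}\le\zeta .
\]
The map $DG_N$ has Lipschitz constant at most $CD$. Using Theorem \ref{thm:eig}(iii) and Lemma \ref{lem:couple}, we see that the following holds w.h.p., for a deterministic $\epsilon=CD\zeta\to0$.
\begin{itemize}
\item[$(*)$] We have $\abs{e_S-\st^*}\le\epsilon$. The remote points of $X$ can be matched injectively to points of $X'$ within distance $\epsilon$. The same is true with $X$ and $X'$ exchanged.
\end{itemize}

\begin{lemma}\label{lem:remote}
Fix $R>0$. W.h.p.\ every $T\ne S$ with $\abs{e_T-e_S}\le R$ is remote.
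\end{lemma}

\begin{proof}
Let $Y$ be the number of sparse $T\ne S$ with $\abs{e_T-e_S}\le2R$. Write $Y=Y_0+Y_1$, where $Y_0$ counts the remote ones. By $(*)$, w.h.p.\ $Y_0$ is at most the number of points of $X'$ within $2R+1$ of $\st^*$. With $\st$ in place of $\st^*$, that number has mean $4R+2$. So Lemma \ref{lem:couple} gives
\begin{equation}\label{eq:tight}
\P(Y_0>s)\le(4R+2)/s+o(1)\qquad\text{for each }s>0 .
\end{equation}

Let $Y_1'$ count those $T$ counted by $Y$ for which $\dist(z_j,Z_T)\le3w$. Then $Y_1\le Y_1'$ w.h.p. Fix $\beta\le\frac14$. Given $(\omega,S)$, the label $j$ is uniform in $S$. So on the event of Lemma \ref{lem:overlap}, applied with $2R$, we have $\E(Y_1'\mid\omega,S)\le\beta Y$. By Markov's inequality, $Y_1\le\sqrt\beta\,Y$ outside an event of probability $\sqrt\beta+o(1)$. In that case $Y_1\le2\sqrt\beta\,Y_0$, which forces $Y_1=0$ unless $Y_0\ge1/(2\sqrt\beta)$. Using \eqref{eq:tight} and letting $\beta\to0$, we find that $Y_1=0$ w.h.p. In particular, $Y$ is tight.

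We still have to exclude sets $T$ that are not sparse. Fix $s\in\N$. Within distance $R$ of a given $e_T$ there are at most $s+1$ points $e_S$ with $S$ sparse and $Y\le s$, because these points are all within $2R$ of each other. Hence the probability that $e_S$ is within $R$ of some $e_T$ with $T$ not sparse is at most $\P(Y>s)+o(1)$, plus $s+1$ times the fraction \eqref{eq:fraction}. Let $L\to\infty$ and then $s\to\infty$.
\end{proof}

Let $J\subset\R$ be a finite union of bounded intervals. Around the independent point $\st$, the expected number of points of $X'$ in a set equals its length. The expected number of points that are not remote, in a bounded window, is $o(1)$. By Lemma \ref{lem:couple}, it follows that w.h.p.\ all points of $X'$ in $\st^*+J$ are remote, and that $X'$ has no point within $2\epsilon$ of $\st^*+(\partial J\cup\set0)$.

By $(*)$, each point of $X'$ in $\st^*+J$ is then matched to a point of $X$ in $e_S+J$ other than $e_S$. Conversely, by Lemma \ref{lem:remote} and $(*)$, each point of $X-\delta_{e_S}$ in $e_S+J$ is matched to a point of $X'$ in $\st^*+J$. Thus $(X-\delta_{e_S})(e_S+J)=X'(\st^*+J)$ w.h.p. Since $X'$ and $X$ have the same law, Lemma \ref{lem:couple} gives, for every integer $n\ge0$,
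\begin{equation}\label{eq:palm}
\P\set{(X-\delta_{e_S})(e_S+J)=n}-\P\set{X(\st+J)=n}\longrightarrow0 .
\end{equation}

Let $\pi_n=\P\set{X(\st+J)=n}$. Because $S$ is uniform among the $D$ label sets and $\st$ is uniform on a circle of length $D$,
\[
(n+1)\pi_{n+1}=\E\sum_T\chi_J(e_T-\st)\,\chi_{\set{n+1}}\big(X(\st+J)\big)=\int_J\P\set{X(e_S+J-s)=n+1}\mathrm ds .
\]
For $s\in J$, the set $e_S+J-s$ contains $e_S$. Apply \eqref{eq:palm} to $J-s$, and use the translation invariance of $\st$ and dominated convergence. This gives
\[
(n+1)\pi_{n+1}=\abs J\pi_n+o(1),
\]
where $\abs J$ is the Lebesgue measure of $J$. The variables $X(\st+J)$ have mean $\abs J$, so they are tight. Every limit law satisfies $(n+1)\pi_{n+1}=\abs J\pi_n$, and is therefore the Poisson law with mean $\abs J$.

By Kallenberg's criterion \cite[Theorem 4.7]{Kal}, a sequence of point processes converges to a simple point process if the means and the void probabilities converge for all finite unions of bounded intervals. This completes the proof. \qed

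\appendix

\section{Profiles of one-particle eigenvectors}\label{app:one}

\begin{proof}[Proof of Lemma \ref{lem:one}]
Write $h=h^I$, and let $e$ and $e'$ be the eigenvalues of $u$ and $v$. Set $t=L^{-p-7}$, and suppose that $\norm{u^2-v^2}_\infty<t^2$. Then there is a diagonal matrix $\Sigma$, with entries $s_i=\pm1$, such that $\norm{v-\Sigma u}_\infty\le t$. It follows that $\norm{(\Sigma h\Sigma-e')u}_\infty\le Ct$. With $h_\pm=\frac12(h\pm\Sigma h\Sigma)$, we get
\begin{equation}\label{eq:pm}
\norm{\pa{h_+-\tfrac{e+e'}2}u}_\infty\le Ct,\qquad\norm{\pa{h_--\tfrac{e-e'}2}u}_\infty\le Ct .
\end{equation}
Call a maximal interval on which $s_i$ is constant a \emph{block}. Then $h_+$ is the direct sum of the operators $h^J$ over the blocks $J$, while $h_-$ consists only of the hopping terms between adjacent blocks.

Choose twelve consecutive sites $i_0+1,\dots,i_0+12$ in $I$ that include a maximum point of $\abs u$. The one-step transfer matrices and their inverses are bounded, so
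\begin{equation}\label{eq:two}
\max\set{\abs{u(i)},\abs{u(i+1)}}\ge C^{-1}L^{-1/2}\qquad\text{for }i_0+1\le i\le i_0+11 .
\end{equation}
If $s_{i-1}=s_i=s_{i+1}$, then $(h_-u)(i)=0$. In that case \eqref{eq:pm} and \ref{E2} give $\abs{u(i)}\le CtL^{p+6}=C/L$. In view of \eqref{eq:two}, no four consecutive sites among the twelve have the same sign. Hence every block that meets $\set{i_0+4,\dots,i_0+9}$ has at most three sites.

By \eqref{eq:two}, $\abs u\ge C^{-1}L^{-1/2}$ at one of the sites $i_0+4,i_0+5$, and at one of the sites $i_0+8,i_0+9$. These two sites lie in distinct blocks $J$ and $J'$. Restricting the first bound in \eqref{eq:pm} to each block shows that $\frac{e+e'}2$ is within $CtL^{1/2}$ of both $\sigma(h^J)$ and $\sigma(h^{J'})$. This contradicts \ref{E3}.
\end{proof}

\section{A local limit theorem}

\begin{lemma}\label{lem:llt}
Let $\nu_L$ be probability measures supported in a fixed bounded set, with means $\bar\eps_L$. Suppose that they converge weakly to an absolutely continuous measure $\nu$ with mean $\bar\eps$ and variance $\sigma^2$. If $N=N_L\to\infty$ and $\sqrt N(\bar\eps_L-\bar\eps)\to0$, then the total variation distance between $\nu_L^{*(N-1)}*\nu$ and the Gaussian law with mean $N\bar\eps$ and variance $N\sigma^2$ tends to zero.
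\end{lemma}

\begin{proof}
Convolving with Fej\'er kernels, we can approximate the density of $\nu$ in $L^1$ by probability densities $f$ whose characteristic functions $\hat f$ have compact support. So it suffices to treat $\nu_L^{*(N-1)}*f$. After subtracting $N\bar\eps$ and dividing by $\sqrt N$, this law has characteristic function
\[
\e^{-i\sqrt N\bar\eps s}\,\hat\nu_L(s/\sqrt N)^{N-1}\hat f(s/\sqrt N),
\]
which converges pointwise to $\e^{-\sigma^2s^2/2}$. For large $L$ we have $\abs{\hat\nu_L(s)}\le\e^{-cs^2}$ on the support of $\hat f$, for some $c>0$. Near $s=0$ this follows from Taylor's formula, since the variances converge to $\sigma^2>0$. Elsewhere it holds because $\hat\nu_L\to\hat\nu$ locally uniformly and $\abs{\hat\nu(s)}<1$ for $s\ne0$. By dominated convergence and Fourier inversion, the rescaled densities converge pointwise. By Scheff\'e's lemma, they converge in $L^1$.
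\end{proof}

\end{document}
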